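# The approximability of tollbooth pricing on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the tollbooth problem, a seller prices the $m$ edges of a tree, and each customer buys a fixed path if it is within her budget. It has been open whether the optimal revenue can be approximated within a constant factor. We prove that every constant factor is NP-hard. When customers have multiplicities written in binary, we determine the best polynomial-time ratio under the Exponential Time Hypothesis: it is $\Theta(\log m/\log\log m)$. When customers are listed individually, we prove a lower bound within a factor $(\log\log m)^2$ of this. The reductions build on Lee's Generalized Max-Dicut approach to Graph Pricing.

## 1. Introduction

An instance $I$ of **Tollbooth** consists of a tree with $m$ edges and a list of customers. Customer $i$ has a nonempty path $P_i$, a budget $\beta_i$ and a multiplicity $w_i$. Budgets and multiplicities are positive integers written in binary. The goal is to choose nonnegative real edge prices $p$ maximizing

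$$\mathrm{Rev}(p)=\sum_i w_i\,p(P_i)\,\mathbf 1[p(P_i)\le\beta_i],\qquad\text{where } p(P)=\sum_{e\in P}p(e).$$

We write OPT for the maximum. **Unit Tollbooth** is the case in which all $w_i=1$, with repeated customers allowed. This is the original formulation of Guruswami et al. [9].

### Previous results

For Unit Tollbooth, Elbassioni, Raman, Ray and Sitters [5] gave an $O(\log m)$-approximation. Gamzu and Segev [7] improved the ratio to $O(\log m/\log\log m)$, which is still the best known (see [10, 16]). On paths there is a PTAS, due to Grandoni and Rothvoss [8].

Guruswami et al. [9] proved APX-hardness. On stars, the problem contains Graph Pricing. Under the Unique Games Conjecture, it is therefore hard within $2-\varepsilon$ by Khandekar et al. [11], and within $4-\varepsilon$ by Lee [12]. A proof of that conjecture was recently announced [14]; we do not use it.

To my knowledge, no hardness factor above 4 was known, with or without multiplicities. Graph Pricing cannot give one, because it has a 4-approximation [3]. Chalermsook, Laekhanukit and Nanongkai [4] proved nearly tight hardness for pricing arbitrary bundles, and listed tollbooth pricing as an open problem that seemed out of reach of those techniques.

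### New results

Throughout, $N$ is the length of a 3SAT formula. We use the following consequence of the Exponential Time Hypothesis.

> **(H)** For some $\delta>0$, 3SAT cannot be solved in deterministic time $2^{O(N^\delta)}$.

**Theorem 1.** For Unit Tollbooth:

- **(a)** Approximation within any constant $\rho$ is NP-hard. This holds even when the depth of the tree and all budgets are bounded by constants depending on $\rho$.
- **(b)** For each $\varepsilon\in(0,1)$, no polynomial-time algorithm has ratio $(\log m)^{1-\varepsilon}$, unless NP has quasi-polynomial-time algorithms.
- **(c)** Under (H), no quasi-polynomial-time algorithm has ratio $o(\log m/(\log\log m)^3)$.

**Theorem 2.** Tollbooth has a polynomial-time $O(\log m/\log\log m)$-approximation. Under (H), no quasi-polynomial-time algorithm has ratio $o(\log m/\log\log m)$. The lower bound holds even if the tree is rooted and every customer path joins a vertex to one of its descendants.

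**Theorem 3.** For every sufficiently large constant $\rho$, Tollbooth has a $\rho$-approximation running in time $2^{O(m^{256/\rho})}\mathrm{poly}(|I|)$. Under (H), there is an absolute constant $c>0$ such that for no constant $\rho\ge1$ does it have a $\rho$-approximation running in time $2^{O(m^{c/\rho})}\mathrm{poly}(|I|)$.

The lower bounds are the main contribution. The upper bounds follow the framework of [7], with one new step. The enumeration of prices in [7] is not polynomial for binary multiplicities, and we replace it with an ascending-price procedure.

### The idea

Lee [12], building on [11], views a price as either zero or one of $T$ labels, encoded by widely separated scales. A customer is profitable when one of her items has the right label and the other has price zero. Lee's test has two useful features:

- In the satisfiable case, a *small* set of zeros lets almost every item earn its full revenue.
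- In the unsatisfiable case, the revenue is essentially at most the product of the densities of zeros and of nonzeros.

He composes this test with a fixed acyclic digraph on which such products average at most about $1/4$.

We compose a test with these features with a tree of $k$ levels. In the satisfiable case, each level gives away a $1/k$ fraction of its subtrees for free, and the total revenue is $\Omega(k)$. In the unsatisfiable case, a level earns roughly the probability that it is the *last* priced level on a random branch. These probabilities sum to at most 1. Because we only need a bipartite test, it can be built from ordinary Label Cover.

## 2. A gadget from Label Cover

A Label Cover instance consists of a bipartite multigraph $(L,R,E)$ without isolated vertices, a left alphabet $[T]=\{1,\dots,T\}$, a right alphabet $\Sigma$, and a possibly partial map $\pi_e:[T]\to\Sigma$ for each edge. A labeling $(t_u)_{u\in L},(\sigma_v)_{v\in R}$ satisfies $e=(u,v)$ if $\pi_e(t_u)=\sigma_v$. The *value* is the largest fraction of edges satisfied by a labeling.

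A reduction from 3SAT has *error* $\varepsilon$ if satisfiable formulas give value 1 and unsatisfiable formulas give value at most $\varepsilon$. We use two known deterministic reductions. All implicit constants in them are absolute.

**Fact A** (Moshkovitz–Raz [13]). There is $c_0>0$ such that, for $N^{-c_0}\le\varepsilon\le1/2$, there is a reduction with error $\varepsilon$ in which $|E|\le (N/\varepsilon)^{O(1)}$ and $T,|\Sigma|\le2^{(1/\varepsilon)^{O(1)}}$. It runs in time $N^{O(1)}2^{(1/\varepsilon)^{O(1)}}$.

**Fact B** (the PCP theorem [1, 2] and parallel repetition [15], in the regular form of [6]). For $0<\varepsilon\le1/2$, there is a reduction with error $\varepsilon$ in which the graph is left-regular and $T,|\Sigma|\le(1/\varepsilon)^{O(1)}$. Both $|E|$ and the running time are $N^{O(\log(1/\varepsilon))}$.

For a distribution $D$ and a function $f$, we write $D(f)=\mathbb E_{a\sim D}f(a)$.

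**Lemma 4.** Let $k\ge2$ be a power of two. Given a Label Cover instance, one can construct the following in time polynomial in its size and in $k$:

- a set $A$ with $2\le|A|\le|E|\cdot\mathrm{poly}(k,\log|\Sigma|)$, and a distribution $\mu$ on $A$ with full support;
- a prime $q$ with $k^2|E|\le q\le2k^2|E|$;
- a distribution $D_{b,t}$ on $A$ for each $b\in\mathbb F_q$ and $t\in[T]$.

They have the following properties, where $\mathbb E_b$ is over uniform $b\in\mathbb F_q$.

**(G1)** For all $a,b,t$, we have $D_{b,t}(a)\le(q/k)\mu(a)$. For all $a,t$, we have $\mathbb E_bD_{b,t}(a)\le2k\mu(a)$.

**(G2)** If the value is 1, there are a set $Z\subseteq A$ with $\mu(Z)=1/k$ and labels $t_b$ such that every $D_{b,t_b}$ is supported on $Z$.

**(G3)** If the value is at most $1/(16k^4)$, then every $f:A\to[0,1]$ satisfies
$$\mathbb E_b\max_tD_{b,t}(f)\le2\mu(f)+2/k.$$

**(G4)** All the probabilities $\mu(a)$ and $D_{b,t}(a)$ have a common denominator $\Delta$ of polynomial bit length. If the graph is left-regular, then $\Delta\le|E|\cdot\mathrm{poly}(k,\log|\Sigma|)$.

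*Proof.* As in reductions to covering problems [6], we attach a set system to each right vertex.

**The set system.** This is a standard Reed–Solomon construction of almost pairwise independent sets. Let $d=\max(1,\lceil\log_2|\Sigma|\rceil)$. Choose a field $\mathbb K$ of characteristic two with $8k^3d\le|\mathbb K|<16k^3d$, and a subset $\mathbb K_0$ of density $1/k$. Assign to the symbols $\sigma\in\Sigma$ distinct polynomials $g_\sigma$ over $\mathbb K$ of degree less than $d$. Put

$$\Omega=\mathbb K^3,\qquad \Omega_\sigma=\{(r,y_0,y_1): y_0+y_1g_\sigma(r)\in\mathbb K_0\}.$$

Conditional on any $r$, each $\Omega_\sigma$ has probability $1/k$, and $\Omega_\sigma,\Omega_{\sigma'}$ are independent unless $g_\sigma(r)=g_{\sigma'}(r)$. So the functions $\chi_\sigma=k\mathbf 1_{\Omega_\sigma}-1$ satisfy

$$\mathbb E\chi_\sigma^2\le k,\qquad \mathbb E\chi_\sigma\chi_{\sigma'}\le\frac{kd}{|\mathbb K|}\le\frac1{8k^2}\quad(\sigma\ne\sigma').\tag{1}$$

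**The gadget.** Let $A=R\times\Omega$ and $\mu(v,y)=\deg(v)/(|E||\Omega|)$. Choose $q$ by Bertrand's postulate. Map $\mathbb F_q$ to $E$ so that each edge has at most $2q/|E|$ preimages, and let $u(b)$ be the left endpoint of the image of $b$.

To sample from $D_{b,t}$, choose a uniform edge $e=(u(b),v)$ at $u(b)$. Then choose $y$ uniformly from $\Omega_{\pi_e(t)}$, or from $\Omega$ if $\pi_e(t)$ is undefined. Output $(v,y)$. Note that

$$\text{for uniform } b,\text{ each edge is chosen with probability at most }2/|E|.\tag{2}$$

**Properties (G1), (G2) and (G4).** Given $e$, each $y$ has probability at most $k/|\Omega|$. Hence $D_{b,t}(a)\le k|E|\mu(a)\le(q/k)\mu(a)$. The same bound and (2) give the second part of (G1).

For (G2), take a labeling satisfying every edge. Put $t_b=t_{u(b)}$ and $Z=\{(v,y):y\in\Omega_{\sigma_v}\}$.

For (G4), take $\Delta=|E|!\,|\Omega|$ in general. In the left-regular case the left degree divides $|E|$, so $\Delta=|E||\Omega|$ works.

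**Property (G3).** Let $\bar f_v=\mathbb E_{y\in\Omega}f(v,y)$ and

$$\Lambda_v=\{\sigma:\ \mathbb E_{y\in\Omega_\sigma}f(v,y)>\bar f_v+1/(2k)\}.$$

The condition says that $\mathbb E[f(v,\cdot)\chi_\sigma]>1/(2k)$. Write $n=|\Lambda_v|$. By Cauchy–Schwarz and (1),

$$\frac{n^2}{4k^2}\le\mathbb E\Big(\sum_{\sigma\in\Lambda_v}\chi_\sigma\Big)^2\le nk+\frac{n^2}{8k^2},$$

so $n\le8k^3$.

The distribution $D_{b,t}$ depends on $b$ only through $u(b)$. We can therefore choose one label $t_u$ for each $u\in L$ such that $t_{u(b)}$ maximizes $D_{b,t}(f)$ for every $b$. Call $e=(u,v)$ *good* if $\pi_e(t_u)\in\Lambda_v$.

Label each $v$ by a random element of $\Lambda_v$, or arbitrarily if $\Lambda_v$ is empty. This satisfies each good edge with probability at least $1/(8k^3)$. So at most a $1/(2k)$ fraction of the edges are good.

Conditional on an edge that is not good, the expectation of $f$ under the sampling procedure is at most $\bar f_v+1/(2k)$. Conditional on a good edge, it is at most 1. The average of these conditional expectations over a uniform edge is thus at most $\mu(f)+1/k$. Now (2) gives (G3). ∎

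## 3. From labels to prices

Both reductions use separated price scales, as in [11, 12]. Their trees are built from *chains*, which are paths of $\ell$ edges. The value of $\ell$ is fixed separately in each reduction. Every chain has a level in $\{0,\dots,k-1\}$.

Every customer has a level $j\in\{0,\dots,k-1\}$, a position $i\in[\ell]$ and a label $t\in[T]$. Let $M=2kT$. Her budget and her *window* are

$$\beta(j,i,t)=M^{(j\ell+i-1)T+t},\qquad W(j,i,t)=\big(\beta(j,i,t)/M,\ \beta(j,i,t)\big].$$

Budgets increase in the lexicographic order of $(j,i,t)$, and the windows are pairwise disjoint. The windows of level $j$ lie in $(\theta_j,\theta_{j+1}]$, where $\theta_j=M^{j\ell T}$. Given a pricing, call a level-$j$ chain **active** if its total price exceeds $\theta_j$.

Every customer also has a rational *mass*, and the total mass will be at most $kT$. Her multiplicity is her mass divided by her budget. So she contributes at most her mass to the revenue, with equality when her path costs exactly her budget. At the end we discard customers of mass zero and multiply all multiplicities by a common denominator. All revenues below are stated before this scaling.

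Finally, every customer's path is split into a *head* and a *tail*. Given a pricing, a customer is:

- of **type I** if she buys and the price of her head lies in her window;
- of **type II** if the price of her tail lies in her window.

**Lemma 5.** Every pricing satisfies $\mathrm{Rev}(p)\le1+\mathrm{mass}(\text{type I})+\mathrm{mass}(\text{type II})$.

*Proof.* For a buyer of neither type, the head and the tail each cost at most $1/M$ of her budget. Such buyers contribute at most $2kT/M=1$ in total. ∎

For a word $\omega$, we write $\omega_j$ for its $j$-th letter and $\omega|j$ for its prefix of length $j$.

## 4. The reduction with multiplicities

**Proposition 6.** Let $k\ge2$ be a power of two with $16k^4\le N^{c_0}$. In time $N^{O(k)}2^{k^{O(1)}}$, a formula can be mapped to a Tollbooth instance with $k\le m\le N^{O(k)}$ in which all customer paths are descending. Up to a known scaling factor:

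- if the formula is satisfiable, then $\mathrm{OPT}\ge k/2$;
- otherwise, $\mathrm{OPT}\le6$.

*Proof.* Apply Fact A with error $1/(16k^4)$, and then Lemma 4. Set $\ell=q$ and identify $[\ell]$ with $\mathbb F_q$.

**The tree.** For each $0\le j<k$ and each word $x\in A^j$, create a vertical chain $\Gamma_x$ of level $j$. Identify the top of $\Gamma_{xa}$ with the bottom of $\Gamma_x$. A word $\omega\in A^k$ determines a branch $\Gamma_{\omega|0},\dots,\Gamma_{\omega|k-1}$. Its last letter does not affect the branch.

**The customers.** There is a customer for each $(j,i,t)$ and each $\omega\in A^k$. Her head consists of the lowest $i$ edges of $\Gamma_{\omega|j}$. Her tail consists of all chains of level greater than $j$ on the branch $\omega$. Her mass is

$$\frac1\ell\,\mu^k(\omega)\,\frac{D_{i,t}(\omega_{j+1})}{\mu(\omega_{j+1})}.$$

The total mass is $kT$. We have $\ell\le m\le\ell|A|^k\le N^{O(k)}$. The multiplicities have common denominator $\ell\Delta^kM^{k\ell T}$. Since $T\le2^{k^{O(1)}}$, the time bound follows.

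**Satisfiable case.** Take $Z$ and the labels $t_i$ from (G2). If $x\in A^j$ has no letter in $Z$, price $\Gamma_x$ so that, for every $i$, its lowest $i$ edges cost $\beta(j,i,t_i)$ in total. These totals increase with $i$, so the prices are nonnegative. Give all other chains price zero.

Consider a customer $(j,i,t_i,\omega)$ of positive mass such that $\omega|j$ has no letter in $Z$. By (G2), $\omega_{j+1}\in Z$. Her tail is therefore free, and she pays exactly her budget. The revenue is at least

$$\sum_{j=0}^{k-1}(1-1/k)^j=k\big(1-(1-1/k)^k\big)\ge k/2.$$

**Unsatisfiable case.** Fix any pricing.

*Type II.* The tail depends only on $(j,\omega)$, so for each $(j,\omega)$ at most one pair $(i,t)$ gives a customer of type II. By (G1), her mass is at most $\mu^k(\omega)/k$. Summing over $j$ and $\omega$ gives total mass at most 1.

*Type I.* For $\omega\sim\mu^k$, let $G_j$ be the event that the level-$j$ chain on the branch is active and no later chain on it is active. The events $G_0,\dots,G_{k-1}$ are disjoint.

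If $(j,i,t,\omega)$ is of type I, then her head costs more than $\theta_j$ and her tail costs at most $\theta_{j+1}$. Hence $\omega\in G_j$.

For $x\in A^j$, put $f_x(a)=\Pr[G_j\mid \omega|(j+1)=xa]$. The head depends only on $(x,i)$, where $x=\omega|j$. So for each $(x,i)$, at most one label $t$ occurs among customers of type I. By (G3), their total mass is at most

$$\sum_{j=0}^{k-1}\sum_{x\in A^j}\mu^j(x)\,\mathbb E_i\max_tD_{i,t}(f_x)\ \le\ \sum_{j=0}^{k-1}\Big(2\Pr[G_j]+\frac2k\Big)\ \le\ 4.$$

Lemma 5 gives $\mathrm{Rev}(p)\le6$. ∎

## 5. The reduction with unit customers

The previous construction uses at least $|E|$ price scales, so its customers cannot be listed individually. Indeed, Unit Tollbooth with descending paths has a quasi-polynomial-time approximation scheme [5].

To reduce the number of scales, we replace each long chain by many short chains placed side by side. Each short chain holds a pairwise independent sample of the indices $b$. The events in the analysis are then no longer disjoint, and we use the following estimate instead.

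**Lemma 7.** Let $\omega$ be a random word of length $k$. For $0\le j<k$, let $X_j\in\{0,1\}$ be determined by $\omega|(j+1)$, and let $\alpha_j=\Pr[X_j=1\mid\omega|j]$. Let $Q_j$ be the event that $X_h=0$ for all $j<h<k$. Then

$$\mathbb E\sum_{j=0}^{k-1}\alpha_j\mathbf 1_{Q_j}\le1+\ln(k+1).$$

*Proof.* For $0\le j\le k$, put $V_j=\prod_{h=j}^{k-1}(1-X_h)e^{\alpha_h}$. Since $(1-\alpha)e^\alpha\le1$, conditioning successively on shorter prefixes gives $\mathbb EV_j\le1$.

Let $J\in\{0,\dots,k\}$ be the least index such that $X_h=0$ for all $J\le h<k$, and let $S=\sum_{h=J}^{k-1}\alpha_h$. Then $e^S=V_J\le\sum_{j=0}^kV_j$. By Jensen's inequality, $\mathbb ES\le\ln(k+1)$.

The event $Q_j$ holds exactly when $j\ge J-1$. So the sum in the statement is at most $1+S$. ∎

**Proposition 8.** Let $k\ge2$ be a power of two. In time $N^{O(k\log k)}2^{k^{O(1)}}$, a formula can be mapped to a Unit Tollbooth instance with $k\le m\le N^{O(k\log k)}$, depth $k^3$ and budgets at most $2^{k^{O(1)}}$. Up to a known scaling factor:

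- if the formula is satisfiable, then $\mathrm{OPT}\ge k/4$;
- otherwise, $\mathrm{OPT}\le8+2\ln(k+1)$.

*Proof.* Apply Fact B with error $1/(16k^4)$, and then Lemma 4. Now $T=k^{O(1)}$. Set $\ell=k^2$.

Let $C=A\times\mathbb F_q^2$, and let $\kappa$ be the product of $\mu$ with the uniform distribution on $\mathbb F_q^2$. For $c=(a,z_0,z_1)$, write $a(c)=a$ and $b_i(c)=z_0+iz_1$. Since $\ell\le q$, the variables $b_1(c),\dots,b_\ell(c)$ are uniform and pairwise independent when $c\sim\kappa$.

**The tree.** Create a vertex for each word over $C$ of length at most $k$. For $x\in C^j$ with $j<k$ and for $c\in C$, join $x$ to $xc$ by a chain $\Gamma_{x,c}$ of level $j$.

**The customers.** There is a customer for each $(j,i,t)$, each leaf $\omega\in C^k$ and each $c\in C\setminus\{\omega_{j+1}\}$. Put $x=\omega|j$. Her head consists of the $i$ edges of $\Gamma_{x,c}$ nearest to $x$. Her tail is the path from $x$ down to $\omega$. Their union is a path because $c\ne\omega_{j+1}$. Her mass is

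$$\frac1\ell\,\kappa(c)\,\kappa^k(\omega)\,\frac{D_{b_i(c),t}(a(\omega_{j+1}))}{\mu(a(\omega_{j+1}))}.\tag{3}$$

The total mass is at most $kT$. By (G4), the multiplicities have common denominator

$$\ell(\Delta q^2)^{k+1}M^{k\ell T}\le N^{O(k\log k)}2^{k^{O(1)}}.$$

After scaling by this number, we can list all customers individually within the claimed time. The other size bounds follow from $|C|\le N^{O(\log k)}$ and $T=k^{O(1)}$.

**Satisfiable case.** Take $Z$ and the labels $t_b$ from (G2). Call a word *live* if none of its letters $c$ has $a(c)\in Z$. If $x\in C^j$ and $xc$ is live, price $\Gamma_{x,c}$ so that, for every $i$, its first $i$ edges cost $\beta(j,i,t_{b_i(c)})$ in total. Give all other chains price zero.

Suppose that $xc$ is live, $t=t_{b_i(c)}$, and expression (3) is positive. Then $a(\omega_{j+1})\in Z$. In particular $\omega_{j+1}\ne c$, so this customer exists. Her tail is free and she pays exactly her budget. The revenue is at least

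$$\sum_{j=0}^{k-1}(1-1/k)^{j+1}\ge k/4.$$

**Unsatisfiable case.** Fix any pricing. When bounding masses from above, we may include the terms of (3) with $c=\omega_{j+1}$.

*Type II.* For each $(j,\omega)$, at most one pair $(i,t)$ occurs among customers of type II. Summing (3) over $c$ and using (G1) gives mass at most $(2k/\ell)\kappa^k(\omega)$. Summing over $j$ and $\omega$ gives at most $2k^2/\ell=2$.

*Type I.* Draw $\omega\sim\kappa^k$, and let $X_j$ indicate that the level-$j$ chain on the path to $\omega$ is active. Define $\alpha_j$ and $Q_j$ as in Lemma 7. Thus $\alpha_j=\alpha(\omega|j)$, where

$$\alpha(x)=\Pr_{c\sim\kappa}[\Gamma_{x,c}\text{ is active}].$$

Fix $x\in C^j$, and put

$$f_x(a)=\Pr[Q_j\mid \omega|j=x,\ a(\omega_{j+1})=a],\qquad g(b)=\max_tD_{b,t}(f_x)\in[0,1].$$

Consider the level-$j$ customers of type I with $\omega|j=x$. For each of them, $\Gamma_{x,c}$ is active. Also $\omega\in Q_j$, because her tail costs at most $\theta_{j+1}$. For each $(c,i)$, at most one label $t$ occurs. So their total mass, divided by $\kappa^j(x)$, is at most

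$$\mathbb E_{c\sim\kappa}\Big[\mathbf 1[\Gamma_{x,c}\text{ is active}]\cdot\frac1\ell\sum_{i=1}^\ell g(b_i(c))\Big].\tag{4}$$

By pairwise independence, the inner average has mean $\mathbb E_bg(b)$ and variance at most $1/\ell$. Its expected absolute deviation from its mean is therefore at most $1/k$. Using (G3), expression (4) is at most

$$\alpha(x)\,\mathbb E_bg(b)+\frac1k\ \le\ 2\alpha(x)\Pr[Q_j\mid\omega|j=x]+\frac3k.$$

Multiply by $\kappa^j(x)$ and sum over $x$ and $j$. By Lemma 7, the total mass of type I is at most

$$2\,\mathbb E\sum_j\alpha_j\mathbf 1_{Q_j}+3\le5+2\ln(k+1).$$

Lemma 5 completes the proof. ∎

## 6. A matching algorithm

**Proposition 9.** For every integer $B\ge2$, Tollbooth can be approximated within $128(1+\log_B(m+1))$ in deterministic time $2^{O(B)}\mathrm{poly}(|I|)$.

The decomposition and the random zeroing below follow [7], and the rooted dynamic program follows [9]. Step 4 is the new step.

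*Proof.*

**Step 1: decomposition.** Root a tree with $n\ge2$ vertices. Repeatedly mark a lowest vertex whose remaining subtree has more than $n/B$ vertices, and set that subtree aside. Fewer than $B$ vertices get marked. Add the root and close the set under lowest common ancestors. This gives a set $U$ with $|U|<2B$.

Each component of the tree minus $U$ has at most $n/B$ vertices. It has one neighbor in $U$ above it and at most one below it, since the lowest common ancestor of two lower neighbors would lie in the component.

Call a customer *crossing* if her path contains a vertex of $U$. Every other customer lies within one component, and we recurse on the components. The recursion has at most $1+\log_B(m+1)$ depths. Subproblems at the same depth are disjoint, so their pricings can be combined. Each customer is crossing in exactly one subproblem.

It therefore suffices to give a 128-approximation for the crossing customers of one subproblem, and to output the pricing of the best depth. From now on we consider only those customers, and write $\mathrm{OPT}'$ for their optimum. We may assume there is at least one, so $\mathrm{OPT}'\ge1$.

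A *piece* is a component together with its edges to $U$, or a single edge with both ends in $U$. The pieces partition the edges. Each piece contains one or two vertices of $U$. We call these its *boundary* vertices; they are leaves of the piece. Fewer than $2B$ pieces have two boundary vertices. In such a piece, the path between them is the *spine*.

If $P_i$ uses an edge of a piece $X$, then $P_i\cap X$ is a path with an endpoint on the boundary of $X$. Let $S_i$ be the set of pieces $X$ for which $P_i\cap X$ is the spine. At most two of the pieces used by $P_i$ lie outside $S_i$.

**Step 2: local problems.** Let $\lambda$ assign a cap $\lambda_X\ge0$ to each piece that has a spine. For any piece $X$, define $F_X(\lambda)$ to be the maximum of

$$\sum_{i}w_i\,p(P_i\cap X)\,\mathbf 1\Big[p(P_i\cap X)\le\beta_i-\sum_{Y\in S_i\setminus\{X\}}\lambda_Y\Big].\tag{5}$$

The maximum is over a boundary vertex $u$ of $X$ and a pricing $p$ of $X$ in which the spine, if there is one, costs at most $\lambda_X$. The sum is over the customers for whom $P_i\cap X$ is a nonempty path with endpoint $u$. We call the right side of the inequality in (5) the *reduced budget*.

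For fixed $\lambda_X$, the value $F_X(\lambda)$ is nonincreasing in every other cap.

It can also be computed in polynomial time. Root $X$ at $u$. A pricing corresponds to distances $d(v)$ from $u$ that are nondecreasing down the tree. Let $\mathcal D$ consist of 0, the cap $\lambda_X$ if there is one, and the nonnegative reduced budgets.

Take an optimal solution and truncate all distances at $\max\mathcal D$. Then raise each $d(v)$ with $v\ne u$ to the smallest of $\max\mathcal D$ and the upper bounds imposed within the subtree of $v$ by the current buyers and by the cap. This preserves feasibility and does not decrease (5). So some optimum has all distances in $\mathcal D$, and dynamic programming over pairs $(v,d(v))$ finds it.

**Step 3: good caps exist.** Let $w=\sum_iw_i$ and $\beta_{\max}=\max_i\beta_i$. Take an optimal pricing with all prices at most $\beta_{\max}$, and replace every price below $1/(2mw)$ by zero. This loses at most $1/2$, so the resulting pricing $p'$ has revenue at least $\mathrm{OPT}'/2$.

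Let $\mathcal G$ consist of 0 and the powers of two in $[1/(4mw),\,m\beta_{\max}]$. This set has polynomial size. Let $\lambda_X^*$ be the $p'$-price of the spine of $X$, rounded down to $\mathcal G$. It is at least half of that price.

The pricing $p'/2$ respects the caps $\lambda^*$. Under it, every buyer of $p'$ meets her reduced budget in each piece she uses. Choosing the better boundary vertex in each piece gives

$$\Phi:=\sum_XF_X(\lambda^*)\ge\mathrm{Rev}(p')/4\ge\mathrm{OPT}'/8.$$

**Step 4: finding good caps.** We guess the revenues of the pieces rather than their caps. Let $\eta$ be the power of two with $\Phi/(8B)<\eta\le\Phi/(4B)$. For each piece with a spine, define the target

$$\tau_X=\eta\lfloor F_X(\lambda^*)/\eta\rfloor.$$

Since $1/8\le\Phi\le mw\beta_{\max}$, there are polynomially many possibilities for $\eta$. The numbers $\tau_X/\eta$ are fewer than $2B$ nonnegative integers with sum less than $8B$, so there are at most $2^{10B}$ possibilities for them. We try all possibilities.

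For each guess, start with $\lambda=0$. While some piece with a spine has $F_X(\lambda)<\tau_X$, raise $\lambda_X$ to the next element of $\mathcal G$. Abandon the guess if there is no next element. This takes at most $2B|\mathcal G|$ steps.

For the correct guess, $\lambda\le\lambda^*$ holds throughout. Indeed, if $\lambda\le\lambda^*$ and $\lambda_X=\lambda_X^*$, then monotonicity gives $F_X(\lambda)\ge F_X(\lambda^*)\ge\tau_X$, so $\lambda_X$ is not raised.

The correct guess therefore ends with all targets met. Pieces without a spine have $F_X(\lambda)\ge F_X(\lambda^*)$, again by monotonicity. Hence the best guess yields caps with

$$\sum_XF_X(\lambda)\ge\Phi-2B\eta\ge\Phi/2\ge\mathrm{OPT}'/16.$$

**Step 5: combining the pieces.** Independently for each piece $X$, use a maximizer of (5) with probability $1/2$, and use zero prices otherwise.

Suppose customer $i$ contributes to $F_X(\lambda)$. With probability at least $1/8$, the piece $X$ keeps its prices and all pieces outside $S_i\cup\{X\}$ that she uses are zeroed. The other spines on her path respect their caps. So she buys, and her payment within $X$ equals her contribution to $F_X(\lambda)$.

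Payments add over pieces, so the expected revenue is at least $\mathrm{OPT}'/128$. The argument uses only three-wise independence. We can thus try every point of a three-wise independent sample space of polynomial size. ∎

## 7. Proofs of the theorems

In Propositions 6 and 8, an algorithm whose ratio is smaller than the gap between the two cases decides 3SAT. The gap is $k/12$ in Proposition 6 and $\Omega(k/\log k)$ in Proposition 8. Below, $k$ is always a power of two and $N$ is sufficiently large.

**Proof of Theorem 1.** We use Proposition 8.

(a) Take $k$ to be a sufficiently large constant. The reduction then runs in polynomial time, and the depth and budgets are constant.

(b) Take $k=\Theta((\log N)^{2/\varepsilon})$. The reduction runs in quasi-polynomial time, and $\log m=O(k^{1+\varepsilon/2}\log k)$. Hence

$$(\log m)^{1-\varepsilon}=O(k^{1-\varepsilon/2}\log k)=o(k/\log k).$$

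(c) Suppose such an algorithm runs in time $2^{O((\log|I|)^a)}$ for a constant $a\ge1$. Take $k=\Theta(N^\gamma)$ for a small constant $\gamma>0$. Then $\log m=O_\gamma(k\log^2k)$, so

$$\frac{\log m}{(\log\log m)^3}=O_\gamma\Big(\frac k{\log k}\Big).$$

The algorithm's ratio is thus $o(k/\log k)$, and it decides 3SAT. Since $\log|I|\le N^{O(\gamma)}$, the total time is $2^{N^{O(a\gamma)}}$. For small enough $\gamma$, this contradicts (H). ∎

**Proof of Theorem 2.** For the upper bound, use Proposition 9 with $B=\max(2,\lceil\log_2m\rceil)$.

For the lower bound, use Proposition 6 with $k=\Theta(N^\gamma)$, where $0<\gamma<c_0/4$. Then $\log m=O_\gamma(k\log k)$, so $\log m/\log\log m=O_\gamma(k)$. A ratio of $o(\log m/\log\log m)$ is eventually smaller than $k/12$. As in Theorem 1(c), a quasi-polynomial-time algorithm with this ratio contradicts (H) when $\gamma$ is small enough. ∎

**Proof of Theorem 3.** For $\rho\ge256$, use Proposition 9 with $B=\lceil(m+1)^{256/\rho}\rceil$. The ratio is at most $128(1+\rho/256)\le\rho$.

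For the lower bound, use Proposition 6 with $12\rho<k\le24\rho$. The reduction runs in polynomial time, and $m\le N^{K\rho}$ for an absolute constant $K$. A $\rho$-approximation running in time $2^{O(m^{c/\rho})}\mathrm{poly}(|I|)$ would decide 3SAT in time $2^{O(N^{Kc})}$. Taking $c=\delta/K$ contradicts (H). ∎

**What remains open.** For Unit Tollbooth, a factor of $(\log\log m)^2$ separates Theorem 1(c) from the upper bound of [7].
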